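\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}

\title{Non-formality of Torelli groups and Johnson kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Torelli group of a closed surface of genus $g\geq 4$ is $1$-formal by a theorem of Hain. We show that it is not formal, by constructing a triple Massey product in degree $g-1$ that does not contain zero. The same method proves non-formality of the Johnson kernel for $g\geq 3$, of the group $\IA_n$ for $n\geq 3$, of every term of its Andreadakis--Johnson filtration for $n\geq 4$, and of all finite index subgroups of these groups.
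\end{abstract}

\tableofcontents

\section{Introduction and summary}

The Torelli group $\I_g$ of a closed oriented surface $\Sigma$ of genus $g$ consists of the mapping classes that act trivially on $H_1(\Sigma;\Z)$. It is the part of the mapping class group that the symplectic group does not see, and it is the fundamental group of the moduli space of curves with a symplectic basis of homology. Two close relatives are the Johnson kernel $\K_g\subseteq \I_g$, which is generated by the Dehn twists about separating curves \cite{Johnson}, and the group $\IA_n$ of automorphisms of the free group $F_n$ that act trivially on its abelianization \cite{Andreadakis}. The cohomology of these groups is largely unknown for fixed $g$ and $n$.

A group is called formal if the algebra of rational differential forms on its classifying space is quasi-isomorphic to its cohomology \cite{Sullivan,DGMS}. It is called $q$-formal if this holds up to degree $q$, in the sense recalled in Subsection \ref{subsec:formality}. Using Hodge theory, Hain proved that $\I_g$ is $1$-formal for $g\geq 6$ \cite{Hain97}. He later extended this to $g\geq 4$ and showed that it fails for $g=3$ \cite{Hain15}. This theorem is a main input in the study of the abelianization of the Johnson kernel, see \cite{DHP,AFPRW}. It leaves the problem of deciding whether $\I_g$ is formal for $g\geq 4$, which to our knowledge has remained open in every such genus.

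The subsequent progress concerns degrees that are small compared to the genus. Kupers and Randal-Williams \cite{KRWLie} and Felder, Naef and Willwacher \cite{FNW} proved that the Lie algebra of the Torelli group is Koszul in a range of weights that grows with $g$. Gaifullin \cite{Gaifullin} proved that the homology of $\I_g$ is finitely generated and algebraic in a stable range, which supplies the finiteness hypothesis for the computation in \cite{KRWcoh}. None of these results gives an obstruction to formality. Outside of the stable range there is a practical difficulty: a Massey product is only defined up to an indeterminacy, and this involves cohomology groups that have not been computed.

In this paper we settle the problem in every genus. \emph{The groups $\I_g$ and $\K_g$ are formal if and only if $g\leq 2$, and $\IA_n$ is formal if and only if $n\leq 2$.} More precisely, for each group $G$ in the following table we construct classes $x\in H^1(G;\Q)$ and $c\in H^m(G;\Q)$ such that the Massey product $\langle x,x,c\rangle\subseteq H^{m+1}(G;\Q)$ is defined and does not contain $0$.
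\begin{center}
\begin{tabular}{llll}
$G$ & range & $m$ & reference\\ \hline
Torelli group $\I_g$ & $g\geq 3$ & $g-2$ & Theorem \ref{theo:Torelli}\\
Johnson kernel $\K_g$ & $g\geq 3$ & $g-1$ & Theorem \ref{theo:Johnson}\\
$\IA_n$ & $n\geq 3$ & $n-2$ & Theorem \ref{theo:IA}\\
$k$-th Andreadakis--Johnson subgroup $\IA_n(k)$ & $n\geq 4$, $k\geq 1$ & $n-2$ & Theorem \ref{theo:IA}
\end{tabular}
\end{center}
It follows that no finite index subgroup of $G$ is $m$-formal. For $\I_3$ this recovers the failure of $1$-formality found by Hain, and for $\I_4$ it shows that $1$-formality cannot be improved to $2$-formality. For $g\geq 5$ we do not determine the largest $q$ for which $\I_g$ is $q$-formal.

Our tools are elementary, and several of them have been used before. The model for our Massey product is the Heisenberg group of rank $2m+1$, which is $(m-1)$-formal but not $m$-formal, see \cite{CarlsonToledo,Macinic}. A homomorphism to this group amounts to a quadratic relation among classes of degree one. For $\I_g$ and $\IA_n$ all such relations are known by work of Hain \cite{Hain97} and Pettet \cite{Pettet}, but we derive the ones that we need directly from a one-variable Magnus representation. The description of this representation by equivariant intersection numbers appears in \cite{Suzuki,ChurchPixton}. Tori of commuting bounding pair maps were studied by Church and Farb \cite{ChurchFarb}, who detect them in the abelianization. The cycles that we use vanish in the abelianization, and we choose them so that they annihilate the whole indeterminacy. This is why no knowledge of the cohomology is required.

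The paper is organized as follows. Section \ref{sec:background} collects the facts about Massey products and formality that we use. In Section \ref{sec:Heisenberg} we consider any group with a homomorphism to a Heisenberg group. We attach a rational number $L$ to certain configurations of commuting elements, and we show in Theorem \ref{theo:criterion} that $L$ computes the value of a triple Massey product on a cycle.

In Section \ref{sec:surfaces} we construct such homomorphisms for $\I_g$ and $\K_g$ from the homology of an infinite cyclic cover of $\Sigma$. We find configurations with $L=-1$ for $\I_g$ and with $L=\pm4(g-2)^2$ for $\K_g$. We also obtain a class in $H^{g-1}(\I_g;\Q)$ that comes from a nilpotent quotient but is not a polynomial in classes of degree one, see Corollary \ref{cor:indecomposable}. Section \ref{sec:free} treats automorphism groups of free groups.

\section{\label{sec:background}Background on Massey products and formality}

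This section fixes our conventions. General references are \cite{FHT,PapadimaSuciu}. Homology and cohomology have rational coefficients unless others are displayed, and $[g,h]:=ghg^{-1}h^{-1}$.

\subsection{Group cochains and abelian cycles}

Let $G$ be a group and $C^\bullet(G)$ its algebra of inhomogeneous cochains. For $1$-cochains $x,y:G\to\Q$ we have
\begin{equation}
(\delta x)(g,h)=x(g)+x(h)-x(gh),\qquad (x\cup y)(g,h)=x(g)\,y(h).
\end{equation}
In particular $H^1(G)=\mathrm{Hom}(G,\Q)$. We write $\eta(Z)$ for the value of a cohomology class on a homology class, and we normalize the cap product by $(x\eta)(Z)=\eta(x\cap Z)$.

Pairwise commuting elements $g_1,\dots,g_r\in G$ define a homomorphism $\Z^r\to G$. The image of the fundamental class is the \emph{abelian cycle} $\{g_1,\dots,g_r\}\in H_r(G)$. The class $\{g,h\}$ is represented by the bar cycle $[g|h]-[h|g]$, hence
\begin{equation}\label{eqn:cap}
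x\cap\{g,h\}=x(g)\,\{h\}-x(h)\,\{g\}\qquad\text{for all }x\in H^1(G).
\end{equation}

\subsection{Triple Massey products}

Let $A$ be a differential graded algebra with cohomology $H$, and let $a,b,c\in H$ be homogeneous with $ab=0=bc$. Choose representing cocycles, denoted by the same letters, and cochains $\rho,\sigma$ with $\delta\rho=ab$ and $\delta\sigma=bc$. The Massey product $\langle a,b,c\rangle$ is the set of classes of all cocycles
\begin{equation}\label{eqn:Massey}
\rho\,c-(-1)^{|a|}\,a\,\sigma
\end{equation}
obtained in this way. It is a coset of the \emph{indeterminacy} $a\,H^{|b|+|c|-1}+H^{|a|+|b|-1}\,c$. We call it \emph{essential} if it does not contain $0$. The definition shows that
\begin{equation}\label{eqn:rules}
\phi\langle a,b,c\rangle\subseteq\langle\phi a,\phi b,\phi c\rangle,\qquad
\langle a,b,c\rangle\,z\subseteq\langle a,b,cz\rangle,
\end{equation}
for every morphism $\phi$ of differential graded algebras and every homogeneous $z\in H$.

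\subsection{\label{subsec:formality}Formality and the universal Massey product}

A morphism of commutative differential graded algebras is a \emph{$q$-equivalence} if it is bijective on cohomology in degrees $\leq q$ and injective in degree $q+1$. The group $G$ is \emph{$q$-formal} if Sullivan's algebra $A_{\mathrm{PL}}(BG)$ is connected to $(H^\bullet(G),0)$ by a zig-zag of $q$-equivalences, and \emph{formal} if there is such a zig-zag of quasi-isomorphisms. The algebras $A_{\mathrm{PL}}(BG)$ and $C^\bullet(G)$ are quasi-isomorphic as associative algebras \cite[Section 10]{FHT}, so they have the same Massey products.

Homotopy transfer gives $H^\bullet(G)$ the structure of a minimal $A_\infty$-algebra \cite{Kadeishvili}. Its ternary operation $m_3$ is a Hochschild cocycle whose class does not depend on any choices \cite{BKS}. This class is the \emph{universal Massey product} of $G$. One has $\pm m_3(a,b,c)\in\langle a,b,c\rangle$ whenever the right-hand side is defined.

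\begin{lem}\label{lem:consequences}
Let $a,b,c\in H^\bullet(G)$ have positive degrees, and suppose that $\langle a,b,c\rangle\subseteq H^{q+1}(G)$ is defined and essential. Then its restriction to any finite index subgroup $G'\subseteq G$ is essential. Moreover, $G'$ is not $q$-formal, hence not formal, and its universal Massey product is non-zero.
\end{lem}
\begin{proof}
Let $\eta\in\langle a,b,c\rangle$. If $\eta|_{G'}$ were in the indeterminacy for $G'$, then the transfer and the projection formula would place $[G:G']\,\eta$ in the indeterminacy for $G$. This proves the first claim, so we may assume $G'=G$.

The classes $a,b,c$ and the cohomology groups that appear in the indeterminacy have degrees $\leq q$, while $ab$ and $bc$ have degrees $\leq q+1$. Hence the existence of an essential Massey product in these degrees passes in both directions along a $q$-equivalence. An algebra with zero differential has none, so $G$ is not $q$-formal. Finally, since $ab=0=bc$, the Hochschild coboundary of a $2$-cochain $\chi$ takes the value $\pm a\,\chi(b,c)\pm\chi(a,b)\,c$ on $(a,b,c)$. This lies in the indeterminacy, so $m_3$ is not a coboundary.
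\end{proof}

\section{\label{sec:Heisenberg}Application to groups that map to a Heisenberg group}

\subsection{Heisenberg data and their Massey products}

\begin{defi}
A \emph{Heisenberg datum} of rank $m\geq1$ on a group $G$ consists of a symplectic $\Q$-vector space $(W,\omega)$ of dimension $2m$, a homomorphism $v:G\to W$ and a function $U:G\to\Q$ such that
\begin{equation}\label{eqn:datum}
U(gh)=U(g)+U(h)+\omega\big(v(g),v(h)\big)\qquad\text{for all }g,h\in G.
\end{equation}
\end{defi}

In other words, $(v,U)$ is a homomorphism to the rational Heisenberg group $W\times\Q$. From \eqref{eqn:datum} we get $U(g^{-1})=-U(g)$ and
\begin{equation}\label{eqn:conjugation}
U(ghg^{-1})-U(h)=U\big([g,h]\big)=2\,\omega\big(v(g),v(h)\big).
\end{equation}
Therefore commuting elements $g,h$ satisfy $\omega(v(g),v(h))=0$ and $U(gh)=U(g)+U(h)$.

Let $p_1,q_1,\dots,p_m,q_m$ be a symplectic basis of $W$, with $\omega(p_j,q_j)=1$, and write $v=\sum_j(x_jp_j+y_jq_j)$ with $x_j,y_j\in H^1(G)$. In terms of the function
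\begin{equation}\label{eqn:smallu}
u(g):=\tfrac12\Big(U(g)+\sum_{j=1}^m x_j(g)\,y_j(g)\Big),
\end{equation}
condition \eqref{eqn:datum} is equivalent to
\begin{equation}\label{eqn:relation}
u(gh)=u(g)+u(h)+\sum_{j=1}^m x_j(g)\,y_j(h),\qquad\text{i.e.}\quad \delta u=-\sum_{j=1}^m x_j\cup y_j.
\end{equation}

\begin{lem}\label{lem:defined}
Put $z:=x_2\cdots x_m\in H^{m-1}(G)$, with $z=1$ if $m=1$. Then the Massey product
\begin{equation}\label{eqn:ourMassey}
\langle x_1,\,x_1,\,y_1z\rangle\subseteq H^{m+1}(G)
\end{equation}
is defined.
\end{lem}
\begin{proof}
Graded commutativity gives $x_1^2=0$ and $x_jz=0$ for $j\geq2$. Hence $x_1y_1z=\big(\sum_jx_jy_j\big)z$, which vanishes by \eqref{eqn:relation}.
\end{proof}

\subsection{A numerical invariant}

The product $x_1y_1$ need not vanish on $G$, but for a suitable basis it vanishes on the centralizer of $m-1$ commuting elements. This reduces the evaluation of \eqref{eqn:ourMassey} to a computation in degree two.

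\begin{defi}\label{def:configuration}
Consider a Heisenberg datum of rank $m$ on $G$. Let $f_2,\dots,f_m\in G$ be pairwise commuting elements such that $v(f_2),\dots,v(f_m)$ are linearly independent. Denote by $\Lambda\subseteq W$ the span of these vectors and by $C\subseteq G$ the centralizer of $f_2,\dots,f_m$. (For $m=1$ this means $\Lambda=0$ and $C=G$.) A \emph{test configuration} consists of such elements, together with a non-empty finite family of integers $n_i$ and of commuting pairs $\gamma_i,\tau_i\in C$, such that:
\begin{itemize}
\item[(a)] $v(\tau_i)\in\Lambda$ for all $i$;
\item[(b)] the vectors $v(\gamma_i)$ all have the same non-zero image in $W/\Lambda$;
\item[(c)] $\sum_i n_i\{\tau_i\}=0$ in $H_1(C)$.
\end{itemize}
Its \emph{invariant} is the number
\begin{equation}\label{eqn:L}
L:=\sum_i n_i\,U(\tau_i)\in\Q.
\end{equation}
\end{defi}

\begin{theo}\label{theo:criterion}
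Given a test configuration, there is a symplectic basis of $W$ such that every element of the Massey product \eqref{eqn:ourMassey} takes the value $\pm L/2$ on
\begin{equation}\label{eqn:F}
F:=\sum_i n_i\,\{\gamma_i,\tau_i,f_2,\dots,f_m\}\in H_{m+1}(G).
\end{equation}
In particular, if $L\neq0$, then this Massey product is essential.
\end{theo}
\begin{proof}
Commuting elements have orthogonal images under $v$, so $\Lambda$ is isotropic and $v(C)\subseteq\Lambda^\perp$. By (b), the vectors $p_1:=v(\gamma_1)$ and $p_j:=v(f_j)$, for $j\geq2$, form a basis of a Lagrangian subspace. Extend them to a symplectic basis. Then $y_j=\omega(p_j,v(-))$ vanishes on $C$ for $j\geq 2$, and conditions (a) and (b) give
\begin{equation}\label{eqn:values}
x_1(\gamma_i)=1,\qquad y_1(\gamma_i)=x_1(\tau_i)=y_1(\tau_i)=0,\qquad u(\tau_i)=\tfrac12U(\tau_i).
\end{equation}

We first work in $C$, with the class $Z:=\sum_in_i\{\gamma_i,\tau_i\}\in H_2(C)$. By \eqref{eqn:cap}, \eqref{eqn:values} and (c),
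\begin{equation}\label{eqn:capzero}
x_1\cap Z=\sum_in_i\{\tau_i\}=0,\qquad y_1\cap Z=0.
\end{equation}
On $C$ the relation \eqref{eqn:relation} reads $\delta u=-x_1\cup y_1$, and the function $\beta(g):=\frac12x_1(g)^2$ satisfies $\delta\beta=-x_1\cup x_1$. Hence $\langle x_1,x_1,y_1\rangle\subseteq H^2(C)$ is defined, and by \eqref{eqn:Massey} it contains the class $w$ of the cocycle $-(\beta\cup y_1+x_1\cup u)$. By \eqref{eqn:values}, this cocycle takes the value $-u(\tau_i)$ on $[\gamma_i|\tau_i]-[\tau_i|\gamma_i]$. Thus
\begin{equation}\label{eqn:wZ}
w(Z)=-L/2.
\end{equation}

Now consider the homomorphism
\begin{equation}
\phi:C\times\Z^{m-1}\longrightarrow G,\qquad (g,k_2,\dots,k_m)\longmapsto g\,f_2^{k_2}\cdots f_m^{k_m}.
\end{equation}
We have $F=\phi_*(Z\times E)$, where $E$ is the fundamental class of $\Z^{m-1}$. The classes $x_1,y_1$ vanish on $f_2,\dots,f_m$, so $\phi^*x_1$ and $\phi^*y_1$ are pulled back from the factor $C$. Let $\eta$ be any element of \eqref{eqn:ourMassey}. By the two rules \eqref{eqn:rules}, both $\phi^*\eta$ and $w\,\phi^*z$ lie in the Massey product $\langle x_1,x_1,y_1\,\phi^*z\rangle$ of $C\times\Z^{m-1}$. Their difference therefore belongs to the ideal generated by $x_1$ and $y_1$. This ideal vanishes on $Z\times E$ by \eqref{eqn:capzero}, so
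\begin{equation}
\eta(F)=(w\,\phi^*z)(Z\times E)=\pm\,w(Z)\cdot\big(\phi^*z|_{\Z^{m-1}}\big)(E).
\end{equation}
The last factor is $\pm1$ because $x_i(f_j)=\delta_{ij}$. The claim follows from \eqref{eqn:wZ}.
\end{proof}

\section{\label{sec:surfaces}Torelli groups and Johnson kernels}

Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, and let $\omega$ be the intersection form on $H:=H_1(\Sigma;\Z)$. We use the same letter for an oriented curve and its homology class. The handedness of Dehn twists is chosen such that $T_c$ acts on $H$ by $x\mapsto x+\omega(x,c)\,c$. Besides the basic facts on curves in \cite{FarbMargalit}, we need two results.
\begin{itemize}
\item[(F1)] The quotient $\I_g/\K_g$ is abelian \cite{Johnson}.
\item[(F2)] Let $X$ be a surface of genus $2$ with one boundary component, and let $\widehat X$ be obtained by attaching a disk. The kernel of the induced map of mapping class groups is the fundamental group of the unit tangent bundle of $\widehat X$, and the twist $T_{\partial X}$ generates the fundamental group of the fiber \cite[Section 4.2.5]{FarbMargalit}.
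\end{itemize}
The kernel in (F2) acts trivially on $H_1(X;\Z)\cong H_1(\widehat X;\Z)$. The class of $T_{\partial X}$ vanishes in its first rational homology, because the Euler number of the bundle is non-zero.

\subsection{The action on an infinite cyclic cover}

Fix a primitive class $\theta\in H$ and let $\alpha:=\omega(\theta,-):\pi_1(\Sigma)\to\Z$. Let $\widetilde\Sigma$ be the cover with fundamental group $\ker\alpha$. Its homology $H_1(\widetilde\Sigma;\Z)=(\ker\alpha)^{\mathrm{ab}}$ is a module over $R:=\Z[t^{\pm1}]$, and conjugation by $\ell\in\pi_1(\Sigma)$ acts on it as $t^{\alpha(\ell)}$. We write
\begin{equation}
s:=t-1,\qquad \bar s:=t^{-1}-1=-s+O(s^2),
\end{equation}
and regard $R$ as a subring of $\Z[[s]]$. Intersection numbers in $\widetilde\Sigma$ define the pairing
\begin{equation}
\Phi(x,y):=\sum_{k\in\Z}(x\cdot t^ky)\,t^k\in R.
\end{equation}
It is linear in $x$ and semilinear in $y$ with respect to $t\mapsto t^{-1}$. Its value at $t=1$ is the intersection number of the images of $x$ and $y$ in $H$.

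Let $M$ be the quotient of $H_1(\widetilde\Sigma;\Z)$ by its $R$-torsion, and let $V:=\theta^\perp/\Z\theta$. The latter is a unimodular symplectic lattice of rank $2g-2$.

\begin{lem}\label{lem:module}
There is an isomorphism $M\cong V\otimes R$ under which $\Phi$ is the sesquilinear extension of $\omega$, and under which reduction modulo $s$ is the map $M\to V$ induced by the covering.
\end{lem}
\begin{proof}
Represent $\theta$ by a non-separating simple closed curve. Its complement contains a subsurface $X$ of genus $g-1$ with one boundary component, and $H_1(X;\Z)\cong V$. This subsurface lifts to $\widetilde\Sigma$, and the translates of a lift are disjoint. We obtain a map $V\otimes R\to H_1(\widetilde\Sigma;\Z)$ that preserves the pairings. Since $\omega$ is unimodular on $V$, it is the inclusion of an orthogonal direct summand.

The module $H_0(\widetilde\Sigma;\Z)$ is torsion and $H_2(\widetilde\Sigma;\Z)=0$, so $H_1(\widetilde\Sigma;\Z)$ has rank $-\chi(\Sigma)=2g-2$. The complementary summand is thus the torsion submodule. Its image in $\theta^\perp$ is orthogonal to $H_1(X;\Z)$, hence contained in $\Z\theta$. This gives the last claim.
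\end{proof}

We fix such an isomorphism. Every $f\in\I_g$ preserves $\alpha$, so it lifts to $\widetilde\Sigma$, uniquely up to a power of $t$. A lift acts on $M$ by an $R$-linear isometry $\widetilde f$ that is the identity modulo $s$. Suppose that
\begin{equation}\label{eqn:expansion}
\widetilde f=1+\sum_{r\geq k}s^rA_r(f),\qquad A_r(f)\in\mathrm{End}(V),
\end{equation}
for some $k\geq1$. The coefficient of $s^k$ in $\Phi(\widetilde fx,\widetilde fy)=\omega(x,y)$, for $x,y\in V$, gives
\begin{equation}\label{eqn:adjoint}
\omega\big(A_k(f)x,y\big)=(-1)^{k+1}\,\omega\big(x,A_k(f)y\big).
\end{equation}
For the product of two lifts of the form \eqref{eqn:expansion} we have
\begin{equation}\label{eqn:product}
A_k(ff')=A_k(f)+A_k(f'),\qquad A_{2k}(ff')=A_{2k}(f)+A_{2k}(f')+A_k(f)A_k(f').
\end{equation}

For a subsurface $X\subseteq\Sigma$ with one boundary component, let $\theta_X$ be the orthogonal projection of $\theta$ to $H_1(X;\Z)$. It lies in $\theta^\perp$, and we regard it as an element of $V$.

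\begin{lem}\label{lem:twists}
Let $X\subseteq\Sigma$ be a subsurface of positive genus with one boundary component.
\begin{itemize}
\item[$(1)$] The twist $T_{\partial X}$ has a lift with $A_1=0$ and $A_2x=\omega(\theta_X,x)\,\theta_X$.
\item[$(2)$] Let $c,c'$ be disjoint curves that bound a pair of pants together with $\partial X$, and assume $\alpha(c)=0$. Then $T_{c'}T_c^{-1}\in\I_g$ has a lift with $A_1x=\pm\big(\omega(x,c)\,\theta_X-\omega(x,\theta_X)\,c\big)$.
\end{itemize}
\end{lem}
\begin{proof}
A simple closed curve $c$ with $\alpha(c)=0$ has a closed lift $\widetilde c$. The product of the twists about all translates of $\widetilde c$ is a lift of $T_c$, and it acts by
\begin{equation}\label{eqn:PL}
x\longmapsto x+\Phi(x,\widetilde c)\,\widetilde c.
\end{equation}
Choose standard generators $a_i,b_i$ of $\pi_1(X)$ such that $\theta_X=k\,a_1$ for some integer $k$. Then $\alpha(b_1)=k$, and $\alpha$ vanishes on the other generators. The boundary $\prod_i[a_i,b_i]$ has the class $(1-t^k)\,\widetilde a_1$ in $(\ker\alpha)^{\mathrm{ab}}$. So every lift of $\partial X$, with either orientation, has a class of the form $s\,d$ with $d\equiv\pm\theta_X$ modulo $s$. By \eqref{eqn:PL}, the twist $T_{\partial X}$ lifts to $x\mapsto x+s\bar s\,\Phi(x,d)\,d$. This proves (1), since $s\bar s=-s^2+O(s^3)$.

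In case (2) the pair of pants lifts to $\widetilde\Sigma$, so $\widetilde c\,'=\widetilde c+s\,d$ for suitable oriented lifts and some $d$ as above. As $c$ and $c'$ are disjoint, $T_{c'}T_c^{-1}$ lifts to
\begin{equation}
x\longmapsto x+\Phi(x,\widetilde c\,')\,\widetilde c\,'-\Phi(x,\widetilde c)\,\widetilde c
=x+s\,\Phi(x,\widetilde c)\,d+\bar s\,\Phi(x,d)\,\widetilde c+O(s^2),
\end{equation}
which proves (2).
\end{proof}

By item (1), every element of $\K_g$ has a lift that is the identity modulo $s^2$. This \emph{normalized lift} is unique, because $t^j\equiv1$ modulo $s^2$ only for $j=0$. In particular, normalized lifts define a representation of $\K_g$.

\begin{propo}\label{prop:data}
Let $e\in V$ be non-zero.
\begin{itemize}
\item[$(1)$] On $\I_g$, the formulas $v(f):=A_1(f)e \bmod \Q e$ and $U(f):=-\omega(A_2(f)e,e)$ do not depend on the lift. They define a Heisenberg datum of rank $g-2$ with $W=e^\perp/\Q e$, where $e^\perp\subseteq V\otimes\Q$.
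\item[$(2)$] On $\K_g$, the formulas $v(f):=A_2(f)e$ and $U(f):=\omega(A_4(f)e,e)$, applied to normalized lifts, define a Heisenberg datum of rank $g-1$ with $W=V\otimes\Q$. This $v$ is invariant under conjugation by $\I_g$.
\end{itemize}
\end{propo}
\begin{proof}
For $k=1$, equation \eqref{eqn:adjoint} gives $\omega(A_1e,e)=\omega(e,A_1e)$, so $A_1e\in e^\perp$. Multiplying the lift by $t^j$ replaces $A_1$ by $A_1+j$ and $A_2$ by $A_2+jA_1+\binom j2$. This changes neither $v$ nor $U$ in (1).

In both cases we have $U=(-1)^k\omega(A_{2k}e,e)$, with $k=1$ or $k=2$. By \eqref{eqn:product} the map $v$ is a homomorphism, and by \eqref{eqn:product} and \eqref{eqn:adjoint}
\begin{equation}
U(ff')-U(f)-U(f')=(-1)^k\omega\big(A_k(f)A_k(f')e,e\big)=\omega\big(A_k(f)e,A_k(f')e\big).
\end{equation}
This is \eqref{eqn:datum}. Finally, lifts of elements of $\I_g$ are the identity modulo $s$, so conjugating a normalized lift by them gives a normalized lift with the same $A_2$.
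\end{proof}

\subsection{The Torelli group}

Let $a_1,b_1,\dots,a_g,b_g$ be a geometric symplectic basis, with $\omega(a_i,b_i)=1$. We apply Proposition \ref{prop:data} (1) to
\begin{equation}
\theta:=a_1+a_g,\qquad e:=b_1-b_g.
\end{equation}
The classes $a_j,b_j$ with $2\leq j\leq g-1$ then form a symplectic basis of $W$.

Choose nested subsurfaces $X_1\subset\cdots\subset X_{g-1}$ such that $X_j$ has genus $j$ and one boundary component, contains $a_i,b_i$ for $i\leq j$, and is disjoint from the remaining basis curves. Note that $\theta_{X_j}=a_1$ for all $j$. For $2\leq j\leq g-1$, the region between $\partial X_{j-1}$ and $\partial X_j$ is a two-holed torus. Choose a curve $a_j'$ in it, disjoint from $a_j$, such that $a_j\cup a_j'$ cuts it into two pairs of pants, one adjacent to each boundary curve. We obtain pairwise commuting elements
\begin{equation}
\varphi_j:=T_{a_j'}T_{a_j}^{-1}\quad(2\leq j\leq g-1),\qquad \tau:=T_{\partial X_2}
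\end{equation}
of $\I_g$. Since $\omega(a_1,e)=1$ and $\omega(a_j,e)=0$ for $2\leq j\leq g-1$, Lemma \ref{lem:twists} gives
\begin{equation}\label{eqn:Torellivalues}
v(\varphi_j)=\pm a_j,\qquad v(\tau)=0,\qquad U(\tau)=-\omega(a_1,e)^2=-1.
\end{equation}

\begin{theo}\label{theo:Torelli}
For every $g\geq3$ there are classes $x\in H^1(\I_g)$ and $c\in H^{g-2}(\I_g)$ such that $\langle x,x,c\rangle\subseteq H^{g-1}(\I_g)$ is defined and essential. Hence no finite index subgroup of $\I_g$ is $(g-2)$-formal, and all of them have a non-zero universal Massey product.
\end{theo}
\begin{proof}
We construct a test configuration. Take $\varphi_3,\dots,\varphi_{g-1}$ as the elements $f_2,\dots,f_m$, so that $\Lambda$ is spanned by $a_3,\dots,a_{g-1}$. Take the single pair $(\varphi_2,\tau)$ with coefficient $1$. Conditions (a) and (b) of Definition \ref{def:configuration} hold by \eqref{eqn:Torellivalues}.

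Apply (F2) to $X=X_2$. Extension by the identity maps the kernel described there into $\I_g$. Its image commutes with $\varphi_3,\dots,\varphi_{g-1}$, because these are supported outside of $X_2$. So the image lies in $C$, and $\{\tau\}=0$ in $H_1(C)$. This is condition (c). We have $L=U(\tau)=-1$, and the result follows from Theorem \ref{theo:criterion} and Lemma \ref{lem:consequences}.
\end{proof}

\begin{cor}\label{cor:indecomposable}
For $g\geq3$, there is a class in $H^{g-1}(\I_g)$ that is pulled back from a two-step nilpotent quotient of $\I_g$ and does not lie in the subalgebra generated by $H^1(\I_g)$.
\end{cor}
\begin{proof}
Lemma \ref{lem:defined} also applies to the image of $\I_g$ in the Heisenberg group. By naturality, our Massey product contains a class pulled back from this image. That class is non-zero on $F=\{\varphi_2,\tau,\varphi_3,\dots,\varphi_{g-1}\}$. Every product of classes of degree one vanishes on $F$, because every class of degree one vanishes on $\tau$.
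\end{proof}

\begin{rem}
All mapping classes in the proof of Theorem \ref{theo:Torelli} come from the Torelli group of $X_{g-1}$. We may therefore place any number of marked points and boundary components in $\Sigma\setminus X_{g-1}$ and pull back the Heisenberg datum from $\I_g$. This shows that the theorem holds for the Torelli groups of all surfaces of genus $g\geq3$ with marked points and boundary, as defined in \cite{Hain97}.
\end{rem}

\subsection{The Johnson kernel}

The bounding pair maps $\varphi_j$ do not belong to $\K_g$, so we need another configuration. We apply Proposition \ref{prop:data} (2) to
\begin{equation}
\theta:=a_1+\dots+a_g,\qquad e:=(g-2)(b_1+b_2)-2(b_3+\dots+b_g).
\end{equation}
Put $r:=a_3+\dots+a_g$. The only linear relation among $a_1,\dots,a_g$ in $V$ is
\begin{equation}\label{eqn:sumzero}
a_1+a_2+r=0.
\end{equation}
Let $Y_1,\dots,Y_g$ be disjoint one-holed tori with $a_i\cup b_i\subset Y_i$, and let $T_i:=T_{\partial Y_i}\in\K_g$. Since $\theta_{Y_i}=a_i$, Lemma \ref{lem:twists} (1) gives
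\begin{equation}\label{eqn:Johnsonvalues}
v(T_1)=(g-2)\,a_1,\qquad v(T_2)=(g-2)\,a_2,\qquad v(T_j)=-2\,a_j\quad(j\geq3).
\end{equation}

Let $X$ be a subsurface of genus $2$ with one boundary component that contains $Y_1\cup Y_2$ in its interior and is disjoint from the other $Y_j$. For $i=1,2$, let $b_i'$ be a band sum of $b_i$ with $\partial X$ along an arc in $X\setminus Y_{3-i}$. Then $b_i$, $b_i'$ and $\partial X$ bound a pair of pants, and $b_i\cup b_i'$ separates $Y_{3-i}$ from $Y_3\cup\dots\cup Y_g$. We define
\begin{equation}
h_i:=T_{b_i'}T_{b_i}^{-1}\in\I_g,\qquad \kappa:=[h_1,h_2].
\end{equation}
The element $h_i$ commutes with $T_{3-i}$ and with $T_3,\dots,T_g$. By (F1) we have $\kappa\in\K_g$.

\begin{lem}\label{lem:kappa}
We have $\omega\big(v(\kappa),a_2\big)=\pm2(g-2)$.
\end{lem}
\begin{proof}
Fix $i\in\{1,2\}$ and choose a base point in $Y_{3-i}$. Join it to the other side of $b_i\cup b_i'$ by an arc that crosses $b_i$ once and misses $b_i'$. On the fundamental group, $h_i$ fixes the loops on the side of the base point and conjugates the loops on the other side by $b_i^{\epsilon_i}$, for a sign $\epsilon_i$. Since $\alpha(b_i)=1$, the corresponding lift of $h_i$ fixes $\widetilde a_{3-i}$ and multiplies $\widetilde a_3,\dots,\widetilde a_g$ by $t^{\epsilon_i}$. Its coefficient $B_i:=A_1(h_i)$ thus satisfies
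\begin{equation}
B_i\,a_{3-i}=0,\qquad B_i\,r=\epsilon_i\,r.
\end{equation}
By \eqref{eqn:sumzero} we get $B_2a_2=-\epsilon_2r$. The commutator of the two lifts is the normalized lift of $\kappa$, so $A_2(\kappa)=B_1B_2-B_2B_1$ and $A_2(\kappa)\,a_2=-\epsilon_1\epsilon_2\,r$. Using \eqref{eqn:adjoint} with $k=2$, we conclude that
\begin{equation*}
\omega\big(A_2(\kappa)e,a_2\big)=-\omega\big(e,A_2(\kappa)a_2\big)=\epsilon_1\epsilon_2\,\omega(e,r)=2\,\epsilon_1\epsilon_2\,(g-2).\qedhere
\end{equation*}
\end{proof}

\begin{theo}\label{theo:Johnson}
For every $g\geq3$ there are classes $x\in H^1(\K_g)$ and $c\in H^{g-1}(\K_g)$ such that $\langle x,x,c\rangle\subseteq H^{g}(\K_g)$ is defined and essential. Hence no finite index subgroup of $\K_g$ is $(g-1)$-formal, and all of them have a non-zero universal Massey product.
\end{theo}
\begin{proof}
Take $T_3,\dots,T_g$ as the elements $f_2,\dots,f_m$, so that $\Lambda$ is spanned by $a_3,\dots,a_g$. For $h=1,\,h_1,\,h_2,\,h_1h_2$, with respective coefficients $n_h=1,\,-1,\,-1,\,1$, put
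\begin{equation}
\gamma_h:=h\,T_1\,h^{-1},\qquad \tau_h:=h\,T_1T_2\,h^{-1}.
\end{equation}
These are commuting pairs in $C$, because $\K_g$ is normal and each $h$ commutes with $T_3,\dots,T_g$. We also have $\kappa\in C$. By the conjugation invariance of $v$, together with \eqref{eqn:sumzero} and \eqref{eqn:Johnsonvalues},
\begin{equation}
v(\gamma_h)=(g-2)\,a_1\notin\Lambda,\qquad v(\tau_h)=-(g-2)\,r\in\Lambda.
\end{equation}
This proves conditions (a) and (b).

Write $T_i':=h_iT_ih_i^{-1}$ for $i=1,2$. Using that $h_i$ commutes with $T_{3-i}$ and that $h_1h_2=\kappa\,h_2h_1$, we find
\begin{equation}
\tau_1=T_1\cdot T_2,\qquad \tau_{h_1}=T_1'\cdot T_2,\qquad \tau_{h_2}=T_1\cdot T_2',\qquad
\tau_{h_1h_2}=T_1'\cdot\kappa T_2'\kappa^{-1}.
\end{equation}
In each product the two factors lie in $C$ and commute, so both the homology class and $U$ are additive on them. All terms but two cancel in the signed sums. We obtain
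\begin{equation}
\sum_hn_h\{\tau_h\}=\{\kappa T_2'\kappa^{-1}\}-\{T_2'\}=0\quad\text{in }H_1(C),
\end{equation}
which is condition (c). By \eqref{eqn:conjugation}, \eqref{eqn:Johnsonvalues} and Lemma \ref{lem:kappa},
\begin{equation}
L=U(\kappa T_2'\kappa^{-1})-U(T_2')=2\,\omega\big(v(\kappa),v(T_2)\big)=\pm4(g-2)^2\neq0.
\end{equation}
Theorem \ref{theo:criterion} and Lemma \ref{lem:consequences} complete the proof.
\end{proof}

\begin{cor}
The groups $\I_g$ and $\K_g$ of a closed surface of genus $g\geq0$ are formal if and only if $g\leq2$.
\end{cor}
\begin{proof}
The case $g\geq3$ is covered by Theorems \ref{theo:Torelli} and \ref{theo:Johnson}. Both groups are trivial for $g\leq1$ and free for $g=2$ \cite{Mess}. A free group is formal: a graph has no non-zero polynomial $2$-forms, so any linear choice of representatives for $H^1$ defines a quasi-isomorphism of algebras.
\end{proof}

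\section{\label{sec:free}Automorphism groups of free groups}

Let $F_n=\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be the lower central series of the free group. The Andreadakis--Johnson filtration is defined by
\begin{equation}
\IA_n(k):=\ker\big(\Aut(F_n)\to\Aut(F_n/\Gamma_{k+1})\big),\qquad k\geq1,
\end{equation}
so that $\IA_n(1)=\IA_n$. We assume $n\geq3$, put $m:=n-2$ and denote the free generators by $\xi,z_0,\dots,z_m$.

As in Section \ref{sec:surfaces}, the Heisenberg datum comes from an infinite cyclic cover. Define $\alpha:F_n\to\Z$ by $\alpha(\xi)=1$ and $\alpha(z_j)=0$. Then $M:=(\ker\alpha)^{\mathrm{ab}}$ is the free $R$-module on $z_0,\dots,z_m$, with $t$ acting by conjugation with $\xi$. The quotient $M/sM$ embeds in $H_1(F_n;\Z)$, so $\Gamma_2$ maps into $sM$. For $h\in\ker\alpha$ the class of $[g,h]$ is $t^{\alpha(g)}-1$ times the class of $h$. By induction, $\Gamma_{k+1}$ maps into $s^kM$, and the word
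\begin{equation}
w_j:=[\xi,[\xi,\dots,[\xi,z_j]\dots]]\in\Gamma_{k+1}\qquad\text{($k$ copies of $\xi$)}
\end{equation}
has the class $s^kz_j$.

Each $f\in\IA_n(k)$ therefore acts on $M$ by a matrix $\widetilde f\equiv1$ modulo $s^k$, where $z_j\mapsto\sum_i\widetilde f_{ij}\,z_i$. The coefficient $\nu(f)\in\Z$ of $s^k$ in $\widetilde f_{00}$ is additive in $f$. Hence
\begin{equation}\label{eqn:normalized}
f\longmapsto(1+s^k)^{-\nu(f)}\,\widetilde f=1+\sum_{r\geq k}s^rA_r(f)
\end{equation}
is a representation over $\Z[[s]]$ with $A_k(f)_{00}=0$. Its coefficients satisfy \eqref{eqn:product}, so the matrix entries
\begin{equation}
x_j:=(A_k)_{0j},\qquad y_j:=(A_k)_{jm}\qquad(1\leq j\leq m),\qquad u:=(A_{2k})_{0m}
\end{equation}
satisfy \eqref{eqn:relation}. Through \eqref{eqn:smallu} they define a Heisenberg datum of rank $m$ on $\IA_n(k)$, with $v=\sum_j(x_jp_j+y_jq_j)$.

An inner automorphism in $\IA_n(k)$ acts on $M$ by a power of $t$. For $k=1$ this power is removed by the normalization in \eqref{eqn:normalized}, and for $k\geq2$ it equals $1$. So the datum descends to the image of $\IA_n(k)$ in $\Out(F_n)$.

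\begin{theo}\label{theo:IA}
Suppose that $n\geq4$ and $k\geq1$, or that $n=3$ and $k=1$. Let $G$ be $\IA_n(k)$ or its image in $\Out(F_n)$. Then there are classes $x\in H^1(G)$ and $c\in H^{n-2}(G)$ such that $\langle x,x,c\rangle\subseteq H^{n-1}(G)$ is defined and essential. Hence no finite index subgroup of $G$ is $(n-2)$-formal, and all of them have a non-zero universal Massey product.
\end{theo}
\begin{proof}
A test configuration in $\IA_n(k)$ maps to one in the outer group with the same invariant. By Theorem \ref{theo:criterion} and Lemma \ref{lem:consequences}, it suffices to find a configuration in $\IA_n(k)$ with $L\neq0$. When we describe an automorphism, the generators that are not mentioned are fixed. The automorphisms
\begin{equation}
f_j:z_j\longmapsto z_jw_0\qquad(1\leq j\leq m)
\end{equation}
belong to $\IA_n(k)$, commute pairwise and satisfy $v(f_j)=p_j$. We use $f_2,\dots,f_m$ in Definition \ref{def:configuration}, so that $\Lambda$ is spanned by $p_2,\dots,p_m$.

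\smallskip
\noindent\emph{The case $n\geq4$.} Here $m\geq2$. For $h$ in the subgroup $P:=\langle\xi,z_0,z_1\rangle$, define $\lambda_h:z_m\mapsto h^{-1}z_m$. The map $h\mapsto\lambda_h$ is a homomorphism $P\to\Aut(F_n)$. Each $\lambda_h$ commutes with $f_2,\dots,f_m$, and $f_1\lambda_hf_1^{-1}=\lambda_{f_1(h)}$.

Let $N\subseteq P$ be the normal closure of $w_0$. The automorphism $f_1$ induces the identity on $P/N$. Every $h\in N$ lies in $\Gamma_{k+1}$ and has its class in $R\,s^kz_0$. For such $h$ we thus have $\lambda_h\in C$ and $v(\lambda_h)\in\Q p_m\subseteq\Lambda$. Since $f_1(w_1)\,w_1^{-1}\in N$, we can write
\begin{equation}
f_1(w_1)\,w_1^{-1}=\prod_ih_i\,w_0^{n_i}\,h_i^{-1},\qquad h_i\in P,\quad n_i\in\Z.
\end{equation}
We define
\begin{equation}
\gamma_i:=\lambda_{h_i}\,f_1\,\lambda_{h_i}^{-1}=\lambda_{h_if_1(h_i)^{-1}}\,f_1,\qquad
\tau_i:=\lambda_{h_i}\,\lambda_{w_0}\,\lambda_{h_i}^{-1}=\lambda_{h_iw_0h_i^{-1}}.
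\end{equation}
These elements lie in $C$, and $\gamma_i$ commutes with $\tau_i$ because $f_1(w_0)=w_0$. The right-hand expressions show that $v(\tau_i)\in\Lambda$ and $v(\gamma_i)\in p_1+\Lambda$, which gives (a) and (b). By construction,
\begin{equation}
\prod_i\tau_i^{n_i}=[f_1,\lambda_{w_1}]
\end{equation}
is a commutator of two elements of $C$, which gives (c). The function $U$ is additive on $v^{-1}(\Lambda)$, as $\Lambda$ is isotropic. Since $v(\lambda_{w_1})=-q_1$, equation \eqref{eqn:conjugation} yields
\begin{equation}
L=U\big([f_1,\lambda_{w_1}]\big)=2\,\omega(p_1,-q_1)=-2.
\end{equation}

\smallskip
\noindent\emph{The case $n=3$, $k=1$.} Here $m=1$, $\Lambda=0$ and $C=\IA_3$. Define $\lambda_h:z_1\mapsto h^{-1}z_1$ for $h\in\langle\xi,z_0\rangle$, and $\mu:z_1\mapsto\xi^{-1}z_1\xi$. Then $\mu\lambda_h\mu^{-1}=\lambda_{\xi h\xi^{-1}}$, so
\begin{equation}
\tau:=[\mu,\lambda_{w_0}]=\lambda_{[\xi,w_0]}
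\end{equation}
is a commutator in $\IA_3$ that commutes with $f_1$. Hence the pair $(f_1,\tau)$ with coefficient $1$ is a test configuration. On $M$ the element $\tau$ acts by $z_1\mapsto z_1-s^2z_0$. Therefore $u(\tau)=-1$ and $L=U(\tau)=-2$.
\end{proof}

The group $\IA_1$ is trivial, and $\IA_2$ is the free group of inner automorphisms by a classical theorem of Nielsen. Together with Theorem \ref{theo:IA}, this shows that $\IA_n$ is formal if and only if $n\leq2$.

\begin{thebibliography}{99}

\bibitem{Andreadakis} S.~Andreadakis, \emph{On the automorphisms of free groups and free nilpotent groups}, Proc.\ London Math.\ Soc.\ (3) \textbf{15} (1965).

\bibitem{AFPRW} M.~Aprodu, G.~Farkas, S.~Papadima, C.~Raicu and J.~Weyman, \emph{Topological invariants of groups and Koszul modules}, Duke Math.\ J.\ \textbf{171} (2022).

\bibitem{BKS} D.~Benson, H.~Krause and S.~Schwede, \emph{Realizability of modules over Tate cohomology}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{356} (2004).

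\bibitem{CarlsonToledo} J.~Carlson and D.~Toledo, \emph{Quadratic presentations and nilpotent K\"ahler groups}, J.\ Geom.\ Anal.\ \textbf{5} (1995).

\bibitem{ChurchFarb} T.~Church and B.~Farb, \emph{Parameterized Abel--Jacobi maps and abelian cycles in the Torelli group}, J.\ Topol.\ \textbf{5} (2012).

\bibitem{ChurchPixton} T.~Church and A.~Pixton, \emph{Separating twists and the Magnus representation of the Torelli group}, Geom.\ Dedicata \textbf{155} (2011).

\bibitem{DGMS} P.~Deligne, P.~Griffiths, J.~Morgan and D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent.\ Math.\ \textbf{29} (1975).

\bibitem{DHP} A.~Dimca, R.~Hain and S.~Papadima, \emph{The abelianization of the Johnson kernel}, J.\ Eur.\ Math.\ Soc.\ \textbf{16} (2014).

\bibitem{FarbMargalit} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press (2012).

\bibitem{FNW} M.~Felder, F.~Naef and T.~Willwacher, \emph{Stable cohomology of graph complexes}, Selecta Math.\ \textbf{29} (2023).

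\bibitem{FHT} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Rational homotopy theory}, Graduate Texts in Mathematics \textbf{205}, Springer (2001).

\bibitem{Gaifullin} A.~A.~Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem{Hain97} R.~Hain, \emph{Infinitesimal presentations of the Torelli groups}, J.\ Amer.\ Math.\ Soc.\ \textbf{10} (1997).

\bibitem{Hain15} R.~Hain, \emph{Genus 3 mapping class groups are not K\"ahler}, J.\ Topol.\ \textbf{8} (2015).

\bibitem{Johnson} D.~Johnson, \emph{The structure of the Torelli group II: A characterization of the group generated by twists on bounding curves}, Topology \textbf{24} (1985).

\bibitem{Kadeishvili} T.~Kadeishvili, \emph{On the homology theory of fibre spaces}, Russian Math.\ Surveys \textbf{35} (1980).

\bibitem{KRWcoh} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math.\ Pi \textbf{8} (2020).

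\bibitem{KRWLie} A.~Kupers and O.~Randal-Williams, \emph{On the Torelli Lie algebra}, Forum Math.\ Pi \textbf{11} (2023).

\bibitem{Macinic} A.~M\u{a}cinic, \emph{Cohomology rings and formality properties of nilpotent groups}, J.\ Pure Appl.\ Algebra \textbf{214} (2010).

\bibitem{Mess} G.~Mess, \emph{The Torelli groups for genus 2 and 3 surfaces}, Topology \textbf{31} (1992).

\bibitem{PapadimaSuciu} S.~Papadima and A.~Suciu, \emph{Geometric and algebraic aspects of $1$-formality}, Bull.\ Math.\ Soc.\ Sci.\ Math.\ Roumanie \textbf{52} (2009).

\bibitem{Pettet} A.~Pettet, \emph{The Johnson homomorphism and the second cohomology of $IA_n$}, Algebr.\ Geom.\ Topol.\ \textbf{5} (2005).

\bibitem{Sullivan} D.~Sullivan, \emph{Infinitesimal computations in topology}, Publ.\ Math.\ IH\'ES \textbf{47} (1977).

\bibitem{Suzuki} M.~Suzuki, \emph{On the kernel of the Magnus representation of the Torelli group}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{133} (2005).

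\end{thebibliography}

\end{document}
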